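\documentclass[12pt,centertags,oneside]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[a4paper,width=16.2cm,top=3cm,bottom=3cm]{geometry}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}[theorem]{Problem}

\newcommand{\sO}{{\mathcal O}}
\newcommand{\sI}{{\mathcal I}}
\newcommand{\sX}{{\mathcal X}}
\newcommand{\sY}{{\mathcal Y}}
\newcommand{\sZ}{{\mathcal Z}}
\newcommand{\A}{{\mathbb A}}
\newcommand{\C}{{\mathbb C}}
\renewcommand{\P}{{\mathbb P}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\ord}{{\rm ord}}

\title[Smooth rational curves and undecidability]{Undecidability of the existence of a smooth rational curve on a projective variety}
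\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that no algorithm decides whether a smooth complex projective variety, given by equations over $\Q$, contains a smooth rational curve. This holds in every sufficiently large fixed dimension, and also for immersed rational curves. So the embedding problem for smooth projective varieties is undecidable already when the source is the projective line. We also prove that no algorithm decides whether a smooth quasi-projective variety contains a complete curve.
\end{abstract}

\maketitle

\section{Introduction}

Unless a field of definition is mentioned, varieties and curves are taken over $\C$. A {\it rational curve} is an irreducible complete curve with normalization $\P^1$. An {\it immersion} of $\P^1$ is a morphism whose differential vanishes nowhere. The purpose of this paper is to prove the following theorem.

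\begin{theorem}\label{thm1}
There is an integer $n_0$ with the following property. For each $n \ge n_0$, an algorithm associates to every polynomial $P \in \Z[x_1, \ldots, x_{11}]$ a smooth, geometrically connected, projective variety $X$ over $\Q$ of dimension $n$ for which the following conditions are equivalent:
\begin{enumerate}
\item $P$ has a zero in $\Z^{11}$;
\item $X_\C$ contains a smooth rational curve;
\item there is an immersion $\P^1 \to X_\C$.
\end{enumerate}
Consequently, neither {\rm (2)} nor {\rm (3)} is decidable for smooth projective varieties over $\Q$ of dimension $n$.
\end{theorem}

The existence of a smooth rational curve of a given degree is decidable by elimination theory. Hence Theorem \ref{thm1} also shows that the least degree of such a curve, when there is one, is not bounded by any computable function of the equations of $X$.

The closest earlier results that we know concern affine targets or sources of higher dimension. Denef \cite{De78} proved that Hilbert's tenth problem for $\C[t]$ has a negative answer. Kanel-Belov and Chilikov \cite{KC19} proved that the embedding problem for affine varieties is undecidable, see also Koll\'ar \cite{Ko20}. Moret-Bailly \cite{MB05} obtained undecidability for semilocal rings of function fields, and Kim and Roush \cite{KR92} for the field $\C(t_1, t_2)$. We refer to Poonen \cite{Po14} for a survey. The results in one variable use rings of functions without poles at prescribed places. In geometric terms, the curves are required to avoid a given subset, and a projective target comes with no such subset.

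Our main idea is to let the smoothness of the curve enforce this requirement. We pinch a family of projective surfaces along finitely many sections, so that any curve in a fiber through a pinched point is singular. The surfaces are chosen so that the rational curves which miss these points are sections of one elliptic fibration, with slopes prescribed by the parameter. Finally, we put the family in a smooth variety without creating new kinds of rational curves.

Several ingredients come from earlier work. Reading integers from the first order behavior of sections of an isotrivial elliptic surface is due to Denef \cite{De78}. Poonen \cite{Po11} used the exceptional divisor over the origin of a power of an elliptic curve for a similar purpose. Blowing up a point and then a tangent direction, in order to retain first order information on Mordell-Weil groups, is a technique of Dinh and Oguiso \cite{DO19}. The argument which forces a rational curve to be a leaf of a foliation goes back to Bogomolov \cite{Bo77}.

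If the variety is allowed to be open, no condition on the genus or on the singularities of the curve is needed.

\begin{theorem}\label{thm2}
No algorithm decides, for a smooth quasi-projective variety $U$ over $\Q$ of dimension $35$, whether $U_\C$ contains a complete curve.
\end{theorem}

In Section \ref{sect2}, we explain how to obtain smooth projective varieties from a family with suitable properties, see Definition \ref{def22} and Theorem \ref{thm21}. In Section \ref{sect3}, we construct such a family from Shioda's elliptic surface of Mordell-Weil rank $68$. This rank limits the number of unknowns at our disposal. In Section \ref{sect4}, we show that it is large enough, using Sun's theorem on eleven unknowns, and obtain Theorem \ref{thm1}. Theorem \ref{thm2} is proved in Section \ref{sect5}.

Our method leaves the following questions unanswered.

\begin{problem}
Is it decidable whether a smooth projective variety contains a rational curve, possibly singular?
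\end{problem}

This question is close to Hilbert's tenth problem for $\C(t)$. We prove nothing about either of them, since all our surfaces contain singular rational curves.

\begin{problem}
What is the least dimension in which the existence of a smooth rational curve is undecidable?
\end{problem}

\section{General strategy of construction from a marked family}\label{sect2}

Let $\mu$ be the group of sixth roots of unity and let $\Lambda := \Z[\mu]$ be the ring of Eisenstein integers. It is a principal ideal domain.

\begin{definition}\label{def21}
A {\it marked family} is a pair $(\pi, \Sigma)$, defined over $\Qb$, such that
\begin{enumerate}
\item $\pi : \sZ \to B$ is a morphism of projective varieties with $B = (\P^1)^s$ for some $s$;
\item $\Sigma \subset \sZ$ is a disjoint union of finitely many sections of $\pi$; and
\item there is an ample line bundle $H$ on $\sZ$ which, on a Zariski neighborhood of each of these sections, is isomorphic to the pull-back of a line bundle on $B$.
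\end{enumerate}
The line bundle on $B$ in (3) may depend on the section. We write $\sZ_z$ for the fiber over $z \in B$.
\end{definition}

\begin{definition}\label{def22}
A marked family {\it detects a lattice of rank $\rho$} if there is an injective linear map $\lambda : \C^\rho \to \C^s \subset B$, defined over $\Qb$, such that the following holds for every point $z$ of the closure of $\lambda(\C^\rho)$ in $B$:
\begin{enumerate}
\item if $z \in \lambda(\Lambda^\rho)$, then $\sZ_z \setminus \Sigma$ contains a smooth rational curve;
\item if $z \notin \lambda(\Lambda^\rho)$, then $\sZ_z \setminus \Sigma$ contains no rational curve.
\end{enumerate}
\end{definition}

This section is devoted to the following reduction. A family to which it applies will be given in Section \ref{sect3}.

\begin{theorem}\label{thm21}
Assume that some marked family detects a lattice of rank $\rho$. Then there are an integer $n_0$ and an algorithm which associates to every closed subset $Z \subset \A^\rho$, given by equations over $\Q$, a smooth, geometrically connected, projective variety $X$ over $\Q$ of dimension $n_0$ for which the following conditions are equivalent:
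\begin{enumerate}
\item $Z \cap \Lambda^\rho \ne \emptyset$;
\item $X_\C$ contains a smooth rational curve;
\item there is an immersion $\P^1 \to X_\C$.
\end{enumerate}
\end{theorem}

We need two lemmas. The first one makes every curve through $\Sigma$ in a fiber singular.

\begin{lemma}\label{lem21}
Let $(\pi, \Sigma)$ be a marked family. There are a projective variety $\sX$ over $B$ and a finite bijective $B$-morphism $\nu : \sZ \to \sX$, all defined over $\Qb$, such that
\begin{enumerate}
\item $\nu$ restricts to an isomorphism $\sZ \setminus \Sigma \to \sX \setminus \nu(\Sigma)$;
\item the image of any immersion of $\P^1$ into a fiber of $\sX \to B$ is disjoint from $\nu(\Sigma)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\sI$ be the ideal sheaf of $\Sigma$ and $\Sigma'$ the subscheme defined by $\sI^2$. As $\Sigma$ is a disjoint union of sections, $\pi$ gives a finite retraction $\Sigma' \to \Sigma$. By \cite[Th.~5.4]{Fe03}, a projective scheme can be pinched along any finite morphism defined on a closed subscheme. So the push-out $\sX$ of $\Sigma \leftarrow \Sigma' \to \sZ$ is a scheme. It has the same topological space as $\sZ$. Its local ring at $x$ is $\sO_{\sZ, x}$ if $x \notin \Sigma$, and
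\begin{equation}\label{eq21}
\sO_{\sX, x} = \pi^*\sO_{B, \pi(x)} + \sI_x^2 \quad \text{if } x \in \Sigma\, .
\end{equation}
The natural morphism $\nu : \sZ \to \sX$ is finite and bijective, it satisfies (1), and $\pi$ factors through it. By the Artin-Tate lemma, $\sX$ is of finite type. It is proper because $\sZ$ is proper and $\nu$ is finite and surjective.

Consider $H$ on $\sX \setminus \nu(\Sigma)$ and, near each section, the pull-back to $\sX$ of the line bundle on $B$ given by Definition \ref{def21}(3). After shrinking these neighborhoods, all overlaps lie in the open set where $\nu$ is an isomorphism. Hence these line bundles glue to a line bundle $H'$ on $\sX$ with $\nu^*H' \simeq H$. Since $\nu$ is finite and surjective, $H'$ is ample. So $\sX$ is projective.

Let $f$ be an immersion of $\P^1$ into a fiber. This fiber meets $\nu(\Sigma)$ in a finite set, so $f$ lifts to a morphism $\P^1 \to \sZ$. If $f(p) \in \nu(\Sigma)$, then by (\ref{eq21}) the pull-back by $f$ of any germ at $f(p)$ is constant modulo ${\mathfrak m}_p^2$. This means that $df_p = 0$, which is excluded. Thus (2) holds.
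\end{proof}

The second lemma allows us to pass from a singular variety to a smooth one.

\begin{lemma}\label{lem22}
There is an algorithm which, given $N \ge 1$ and equations over $\Q$ of a closed subset $X_0 \subsetneq \P^N$, produces a smooth, geometrically connected, projective variety $X$ over $\Q$ of dimension $2N$ and a morphism from $X$ to an abelian variety such that, over $\C$,
\begin{enumerate}
\item each reduced fiber is empty, or a point, or isomorphic to $X_0$;
\item at least one reduced fiber is isomorphic to $X_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Set $r := 3N+1$ and $b := r + N = 4N+1$. We may assume that the equations of $X_0$ have the same degree $\delta \ge 1$. As $r \ge N+1$, the set $X_0$ is the zero set of $r$ general linear combinations of them. They form a non-zero element $F_0$ of
$$V := H^0(\P^N, \sO(\delta)^{\oplus r})\, .$$
Two distinct points of $\P^N$ impose $2r$ independent conditions on $V$. So the elements of $V$ with at least two zeros form a constructible cone of dimension at most $\dim V - 2r + 2N$. The closure of its image in $V/\C F_0$ is a cone of codimension at least $2r - 2N - 1 = b$. Therefore, general elements $F_1, \ldots, F_b$ of $V$ have the following properties:
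\begin{itemize}
\item[(a)] for $y \in \P^b \setminus \{[1:0:\cdots:0]\}$, the section $\sum_{i=0}^b y_iF_i$ has at most one zero;
\item[(b)] $F_1, \ldots, F_b$ generate $\sO(\delta)^{\oplus r}$.
\end{itemize}
For (b), we use that a globally generated bundle of rank $r$ on $\P^N$ is generated by $r+N$ general sections. By (b), the subscheme
$$X' := \Big\{(x, y) \in \P^N \times \P^b \, \Big|\, \sum_{i=0}^b y_iF_i(x) = 0 \Big\}$$
is a $\P^N$-bundle over $\P^N$. In particular, it is smooth of dimension $2N$.

Fix an elliptic curve $E$ over $\Q$ and a finite surjective morphism
$$\beta : E^b \to (\P^1)^b \to {\rm Sym}^b\, \P^1 = \P^b\, .$$
For $g \in {\rm GL}(b+1)$, let $X$ be the fiber product of $X' \to \P^b$ and $g \circ \beta$. By Kleiman's transversality theorem \cite{Kl74}, for general $g$,
\begin{itemize}
\item[(c)] $X$ is smooth of pure dimension $2N$.
\end{itemize}
Each fiber of $X \to \P^N$ is the inverse image in $E^b$ of a linear subspace of $\P^b$ of positive dimension. It is connected by Bertini's connectedness theorem \cite[Th.~3.3.3]{La04}. Hence $X$ is geometrically connected. The fibers of $X \to E^b$ are those of $X' \to \P^b$. So (1) and (2) follow from (a) and the choice of $F_0$.

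Each general choice above is made in a dense open subset of an affine space, so it can be made over $\Q$. All required conditions can be tested by elimination theory. An exhaustive search therefore finds suitable $F_0, \ldots, F_b$ and $g$.
\end{proof}

\noindent
{\it Proof of Theorem \ref{thm21}.}
Let $\sX$ be as in Lemma \ref{lem21}. Choose a finite surjective morphism $E^s \to B$ over $\Q$, where $E$ is an elliptic curve, and set $\sX' := \sX \times_B E^s$. Fix a number field $K \subset \C$ over which $\sX' \to B$ and $\lambda$ are defined. We regard the $K$-scheme $\sX'$ as a projective $\Q$-scheme and embed it as a proper closed subscheme of some $\P^N_\Q$. These data do not depend on $Z$. Set $n_0 := 2N$.

Given $Z$, we compute the closure $T$ of $\lambda(Z)$ in $B$ and its inverse image $X_0$ in $\sX'$. Since $\lambda$ is a closed embedding into $\C^s$, we have $T \cap \C^s = \lambda(Z)$. Hence (1) holds if and only if $T$ meets $\lambda(\Lambda^\rho)$.

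Consider first the complex algebraic set $X_0 \otimes_K \C$. If (1) holds, it contains a smooth rational curve by Definition \ref{def22}(1) and Lemma \ref{lem21}(1). Conversely, any immersion of $\P^1$ into it has constant projection to $E^s$. So it gives an immersion into the fiber of $\sX$ over a point $z \in T$. By Lemma \ref{lem21}, $\sZ_z \setminus \Sigma$ contains a rational curve. Then $z \in \lambda(\Lambda^\rho)$ by Definition \ref{def22}(2), and (1) holds. Thus the three conditions are equivalent with $X_0 \otimes_K \C$ in place of $X_\C$.

The conditions (2) and (3) are invariant under automorphisms of the field $\C$, and $X_0 \otimes_\Q \C$ is a disjoint union of conjugates of $X_0 \otimes_K \C$. So the equivalence holds for $X_0 \otimes_\Q \C$ as well. Finally, apply Lemma \ref{lem22} to $X_0 \subset \P^N_\Q$. An abelian variety contains no rational curve. Hence the resulting $X_\C$ satisfies (2), or (3), exactly when $X_0 \otimes_\Q \C$ does.
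\hfill $\square$

\section{Existence of a marked family which detects a lattice}\label{sect3}

Our goal in this section is the following result.

\begin{theorem}\label{thm31}
There is a marked family of surfaces which detects a lattice of rank $34$.
\end{theorem}

Let $C$ and $E$ be the smooth projective curves with affine equations
$$C : u^6 = t^{360} + 1 \quad \text{and} \quad E : y^2 = x^3 + 1\, ,$$
the origin $O$ of $E$ being at infinity. An element $\varepsilon \in \mu$ acts on them by
$$(t, u) \mapsto (t, \varepsilon u) \quad \text{and} \quad (x, y) \mapsto (\varepsilon^{-2}x, \varepsilon^{-3}y)\, .$$
This action identifies ${\rm End}\,(E)$ with $\Lambda$. We say that a function or a form has {\it weight} $k$ if every $\varepsilon^*$ multiplies it by $\varepsilon^k$. The form $\omega := dx/y$ and the function $e := -2x/y$ have weight $1$. Moreover, $e$ is a local coordinate at $O$ and $de = \omega$ at this point. Note that $O$ is the only point of $E$ fixed by the whole group $\mu$, because $1 - \varepsilon$ is a unit of $\Lambda$ when $\varepsilon$ has order $6$.

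The quotient of $C$ by $\mu$ is the map $t : C \to \P^1$. It is totally ramified at the $360$ zeros $c_1, \ldots, c_{360}$ of $u$, and unramified elsewhere since $6$ divides $360$. The function $u$ is a local coordinate at each $c_j$. Set $t_j := t(c_j)$.

Let $W$ be the space of holomorphic $1$-forms of weight $1$ on $C$. Define the {\it slope map}
$$\sigma : W \to \C^{360}\, ; \quad \alpha \mapsto \Big(\frac{\alpha}{du}(c_j)\Big)_{1 \le j \le 360}\, ,$$
and set $B := (\P^1)^{360}$.

\begin{lemma}\label{lem31}
The map $\sigma$ is injective. A point of the closure of $\sigma(W)$ in $B$ either belongs to $\sigma(W)$ or has at least $62$ coordinates equal to $\infty$.
\end{lemma}

\begin{proof}
A rational $1$-form of weight $1$ can be written as $p(t)\,dt/u^5$ with $p \in \C(t)$. The form $dt/u^5$ has neither zeros nor poles on the affine part of $C$, and it vanishes to order $298$ at each point at infinity. So the elements of $W$ correspond to the polynomials $p$ of degree at most $298$. The $j$-th coordinate of $\sigma(\alpha)$ vanishes if and only if $p(t_j) = 0$. Hence $\sigma(\alpha)$ has at least $62$ non-zero coordinates when $\alpha \ne 0$.

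The Zariski closure of $\sigma(W)$ is also its Euclidean closure. Let $z = \lim \sigma(\alpha_k)$ be a point of it. If $(\alpha_k)$ has a bounded subsequence, then $z \in \sigma(W)$. Otherwise, $\|\alpha_k\| \to \infty$ and we may assume that $\alpha_k/\|\alpha_k\|$ tends to some $\alpha \ne 0$. Then $z_j = \infty$ whenever the $j$-th coordinate of $\sigma(\alpha)$ is non-zero.
\end{proof}

Let $M$ be the $\Lambda$-module of $\mu$-equivariant morphisms $\varphi : C \to E$. Each of them sends every $c_j$ to $O$. Define
$$L := \{\varphi^*\omega \, |\, \varphi \in M\} \subset W\, .$$

\begin{lemma}\label{lem32}
We have $L = \Lambda\alpha_1 \oplus \cdots \oplus \Lambda\alpha_{34}$, where the forms $\alpha_i$ are defined over $\Qb$ and linearly independent over $\C$.
\end{lemma}

\begin{proof}
The non-zero elements of $M$ are the maps $(x, y) = (\xi(t)/u^2, \eta(t)/u^3)$ with $\xi, \eta \in \C(t)$ and
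$$\eta^2 = \xi^3 + t^{360} + 1\, .$$
So $M$ is the Mordell-Weil group of this elliptic curve over $\C(t)$. By a theorem of Shioda \cite{Sh92}, it is a finitely generated abelian group of rank $68$. The map $\varphi \mapsto \varphi^*\omega$ is $\Lambda$-linear, and it is injective since the only constant element of $M$ is $O$. Hence $M$ is a free $\Lambda$-module of rank $34$.

Let $\varphi_1, \ldots, \varphi_{34}$ be a basis and set $\alpha_i := \varphi_i^*\omega$. Embed $C$ in its Jacobian $J$ with base point $c_1$. The maps $\varphi_i$ extend to a homomorphism $\Phi : J \to E^{34}$. Like any homomorphism between abelian varieties over $\Qb$, it is defined over $\Qb$. If the $\alpha_i$ were linearly dependent over $\C$, then $\Phi^*$ would kill a non-zero invariant $1$-form and $\Phi$ would not be surjective. By Poincar\'e reducibility, its image would lie in the kernel of a non-zero homomorphism $E^{34} \to E$. This would be a non-trivial $\Lambda$-linear relation among the $\varphi_i$, a contradiction.
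\end{proof}

We now construct the family. Let $\mu$ act diagonally on $Y := C \times E$ and set $p_j := (c_j, O)$. Only finitely many points of $Y$ have a non-trivial stabilizer. Let $Q$ be the set of those which are different from all the $p_j$. Each curve $\{c_j\} \times E$ meets $Q$, for instance at its points of order $2$.

Write the $j$-th coordinate of $B$ as $z_j = z_j'/z_j''$ in homogeneous coordinates. Near $\{p_j\} \times B$, the expression
$$\ell := z_j''e - z_j'u$$
is a section of the pull-back of $\sO(1)$ from the $j$-th factor of $B$. Let $\sI$ be the ideal sheaf on $Y \times B$ which is equal to $(\ell) + (u, e)^2$ near each $\{p_j\} \times B$ and is trivial elsewhere. Over $z \in B$, it defines at $p_j$ the subscheme of length $2$ with slope $z_j$.

\begin{definition}\label{def31}
Let $\sY$ be the blow-up of $Y \times B$ along $\sI$. The group $\mu$ acts on $\sY$, trivially on $B$. We set $\sZ := \sY/\mu$ and denote by $\pi : \sZ \to B$ the projection.
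\end{definition}

Here is the local description of $\sY$ over $\{p_j\} \times B$. Put $m := u$ and $\ell = e - z_ju$ where $z_j \ne \infty$. Near $z_j = \infty$, put $m := e$ and rescale $\ell$ to $u - e/z_j$. Then $\ell$ and $m$ are relative local coordinates of weight $1$ and $\sI = (\ell, m^2)$. So $\sY$ has the two charts
\begin{equation}\label{eq31}
\ell = m^2v \qquad \text{and} \qquad m^2 = \ell v'\, , \qquad \text{with } v' = 1/v\, .
\end{equation}
In particular, $\sY$ is normal, and so is $\sZ$. The singular locus of $\sY$ over $\{p_j\} \times B$ is the section $S_j$ given by $\ell = m = v' = 0$.

In a fiber $\sY_z$, the exceptional curve $G_j$ over $p_j$ is a projective line with coordinate $v$, which has weight $-1$. It meets $S_j$ at $v = \infty$. Let $o_j \in G_j$ be the point $v = 0$.\begin{definition}\label{def32}
Let $\Sigma \subset \sZ$ be the image of $(Q \times B) \cup S_1 \cup \cdots \cup S_{360}$.
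\end{definition}

Thus the only points of $\sY_z$ which have a non-trivial stabilizer and do not lie over $\Sigma$ are $o_1, \ldots, o_{360}$.

\begin{lemma}\label{lem33}
The pair $(\pi, \Sigma)$ is a marked family.
\end{lemma}

\begin{proof}
The construction is defined over $\Qb$, and only Definition \ref{def21}(3) needs a proof. There are line bundles $H_Y$ on $Y$ and $H_B$ on $B$ such that the tensor product $H_0$ of their pull-backs with the invertible sheaf $\sI\sO_\sY$ is ample. The bundle $H_Y$ is trivial on a neighborhood of the finite set $Q \cup \{p_1, \ldots, p_{360}\}$. The sheaf $\sI\sO_\sY$ is trivial near $Q \times B$. Near $S_j$, it is generated by $\ell$ by (\ref{eq31}), so it is the pull-back of $\sO(-1)$ from the $j$-th factor of $B$. Hence $H_0$ is a pull-back from $B$ near the inverse image of each section in $\Sigma$.

Let $H$ be the norm of $H_0$ for the finite morphism $\sY \to \sZ$ of normal varieties. Its pull-back to $\sY$ is $\bigotimes_{\varepsilon \in \mu} \varepsilon^*H_0$, so $H$ is ample. The norm commutes with restriction to open subsets of $\sZ$, and it sends the pull-back of a line bundle to the sixth power of that bundle. Therefore, $H$ has the required property.
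\end{proof}

It remains to determine the rational curves in $\sZ_z \setminus \Sigma$. The invariant function $t$ defines a morphism $t : \sZ \to \P^1$.

\begin{lemma}\label{lem34}
If $z \in \sigma(L)$, then $\sZ_z \setminus \Sigma$ contains a smooth rational curve.
\end{lemma}

\begin{proof}
Write $z = \sigma(\varphi^*\omega)$ with $\varphi \in M$. The graph of $\varphi$ lifts to an equivariant morphism $C \to \sY_z$. Near $c_j$, the function $e \circ \varphi$ has weight $1$, so it is of the form $z_ju + O(u^7)$. Hence $v = O(u^5)$ along the lift, and $c_j$ is sent to $o_j$. So the induced morphism $\P^1 = C/\mu \to \sZ_z$ avoids $\Sigma$. It is a section of $t$, and hence a closed embedding.
\end{proof}

\begin{proposition}\label{prop31}
Let $z$ be a point of the closure of $\sigma(W)$ in $B$. If $\sZ_z \setminus \Sigma$ contains a rational curve, then $z \in \sigma(L)$.
\end{proposition}

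\begin{proof}
Let $R$ be such a curve. Let $R' \subset \sY_z$ be its reduced inverse image and $\widetilde R$ the normalization of $R'$, which may be disconnected. Since $\mu$ acts freely outside a finite subset of $\sY_z$, we obtain a Galois covering
$$q : \widetilde R \to \P^1$$
with group $\mu$ over the normalization of $R$. For $p \in \widetilde R$, let $a(p)$ be the order of the stabilizer of $p$, that is, the ramification index of $q$ at $p$. As $R$ avoids $\Sigma$, we have $a(p) = 1$ unless $p$ maps to one of the points $o_j$. We will use twice that a germ at $p$ which vanishes at $p$ and is invariant under the stabilizer has order at least $a(p)$.

\medskip\noindent
{\it Step 1. The map $t$ is not constant on $R$.}
Assume that it is. If its value is not one of the $t_j$, then $q$ is unramified. So the components of $\widetilde R$ are rational, whereas they are copies of $E$. If its value is $t_j$, then $R'$ contains either $G_j$ or the proper transform of $\{c_j\} \times E$. The first curve meets $S_j$ and the second one meets $Q$. Each case is impossible.

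\medskip
Denote by $d \ge 1$ the degree of the map $\tau : \P^1 \to \P^1$ induced by $t$ on the normalization of $R$. If $p \in \widetilde R$ lies over $c_j$, then the ramification index of $\tau$ at $q(p)$ is
\begin{equation}\label{eq32}
6\, \ord_p(u)/a(p)\, .
\end{equation}

\medskip\noindent
{\it Step 2. We have $z \in \sigma(W)$.}
Suppose that $z_j = \infty$. We claim that the index (\ref{eq32}) is at least $6$ for every $p$ over $c_j$. This is clear if $a(p) = 1$. Otherwise, $p$ maps to $o_j$, where $u = e^2v$ by (\ref{eq31}). The function $ev$ is invariant and vanishes at $o_j$. So $\ord_p(u) \ge \ord_p(ev) \ge a(p)$, which gives the claim.

Thus the fiber $\tau^{-1}(t_j)$ contributes at least $5d/6$ to the total ramification of $\tau$, which is $2d-2$. Hence at most two coordinates of $z$ are infinite. By Lemma \ref{lem31}, we have $z = \sigma(\alpha)$ for some $\alpha \in W$.

\medskip\noindent
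{\it Step 3. The form $\theta := \omega - \alpha$ on $Y$ pulls back to zero on $\widetilde R$.}
This form is holomorphic, closed and of weight $1$. Let $\widetilde\theta$ be its pull-back. Then $\widetilde\theta^{\otimes 6} = q^*\Theta$ for a rational section $\Theta$ of $K_{\P^1}^{\otimes 6}$. The section $\Theta$ is regular at $q(p)$ as soon as
\begin{equation}\label{eq33}
\ord_p(\widetilde\theta) \ge a(p) - 1\, .
\end{equation}
We only need to check this inequality when $p$ maps to some $o_j$.

Let $h$ be the holomorphic primitive of $\theta$ near $p_j$ with $h(p_j) = 0$. It has weight $1$, so its Taylor series in $(u, e)$ only involves degrees congruent to $1$ modulo $6$. Since $z = \sigma(\alpha)$, its linear part is $e - z_ju = \ell$. Near $o_j$ we have $e = z_ju + u^2v$, and therefore
$$h = u^2v + O(u^7)\, .$$
So $h/u$ is holomorphic near $o_j$, invariant, and zero at $o_j$. It follows that $\ord_p(h) > a(p)$, and (\ref{eq33}) holds. Thus $\Theta$ is regular on $\P^1$, and hence zero.

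\medskip\noindent
{\it Step 4. We have $d = 1$ and $\alpha \in L$.}
Let $\Gamma$ be the image of $R'$ in $Y$. By Step 1, $\widetilde R$ is also the normalization of $\Gamma$. The restriction of $\theta$ to each fiber of $Y \to C$ vanishes nowhere. So the level sets of a local primitive of $\theta$ are smooth curves transverse to these fibers. By Step 3, the germ of $\Gamma$ at any of its points is such a level set. Hence $\Gamma = \widetilde R$ is smooth and \'etale over $C$, of degree $d$.

In particular, $\ord_p(u) = 1$ at every point $p$ of $\Gamma$ over $c_j$. If $p = p_j$, the index (\ref{eq32}) is $1$. At every other such point, it is $6$. So each of the $360$ fibers $\tau^{-1}(t_j)$ contributes at least $5(d-1)/6$ to the ramification of $\tau$. We obtain
$$2d - 2 \ge 300\,(d-1)\, ,$$
that is, $d = 1$. Therefore, $\Gamma$ is the graph of a morphism $\varphi : C \to E$. It is equivariant because $\Gamma$ is invariant under $\mu$. By Step 3, $\alpha = \varphi^*\omega$ belongs to $L$.
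\end{proof}

\noindent
{\it Proof of Theorem \ref{thm31}.}
Define $\lambda(x_1, \ldots, x_{34}) := \sigma(\sum x_i\alpha_i)$. By Lemmas \ref{lem31} and \ref{lem32}, this linear map is injective and defined over $\Qb$, and $\lambda(\Lambda^{34}) = \sigma(L)$. The theorem now follows from Lemmas \ref{lem33}, \ref{lem34} and Proposition \ref{prop31}.
\hfill $\square$

\section{A variety attached to a Diophantine equation}\label{sect4}

By Theorems \ref{thm21} and \ref{thm31}, we can encode any system of equations in at most $34$ unknowns over $\Lambda$. We now choose the system. We use the following refinement of the theorem of Davis, Putnam, Robinson and Matiyasevich.

\begin{theorem}[Sun \cite{Su21}]\label{thm41}
No algorithm decides whether a polynomial $P \in \Z[x_1, \ldots, x_{11}]$ has a zero in $\Z^{11}$.
\end{theorem}

Denef \cite{De75} showed with Pell equations that $\Z$ is Diophantine in every quadratic ring. We follow his method while counting the unknowns. An analogous count for $\Z[\sqrt{-1}]$, with all variables tested at once, is due to Matiyasevich and Sun \cite{MS25}.

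\begin{lemma}\label{lem41}
If $f, g \in \Lambda$ satisfy $f^2 - 2g^2 = 1$, then $f, g \in \Z$.
\end{lemma}

\begin{proof}
The number $\gamma := f + g\sqrt 2$ is a unit of the abelian field $F := \Q(\sqrt{-3}, \sqrt 2)$. So $\zeta := \overline\gamma/\gamma$ is an algebraic integer all of whose conjugates have modulus $1$. Hence it is a root of unity. Since $F$ has degree $4$ and does not contain $\sqrt{-1}$, we have $\zeta \in \mu$. The automorphism of $F$ which fixes $\Lambda$ and sends $\sqrt 2$ to $-\sqrt 2$ inverts $\gamma$ and $\overline\gamma$, and it fixes $\zeta$. So $\zeta = \pm 1$. If $\zeta = -1$, then $f$ and $g$ are purely imaginary. They then belong to $\sqrt{-3}\,\Z$, and $3$ divides $f^2 - 2g^2$, which is false. Thus $f$ and $g$ are real.
\end{proof}

Given $P \in \Z[x_1, \ldots, x_{11}]$, consider the $22$ unknowns
$$x_1, \ldots, x_{11}, \quad f_1, g_1, f_2, g_2, f_3, g_3, \quad a_1, b_1, a_2, b_2, \quad c\, .$$
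With the abbreviation $w := 1 + 2\sum_{i=1}^{11} x_ig_1^{i-1}$, we impose the equations

\medskip
{\bf (E1)} \ $P(x_1, \ldots, x_{11}) = 0$;

\smallskip
{\bf (E2)} \ $f_i^2 - 2g_i^2 = 1$ \ for $i = 1, 2, 3$;

\smallskip
{\bf (E3)} \ $g_1 = (2a_1+1)(3b_1+1)\prod_{i=1}^{11}(3x_i+1)$;

\smallskip
{\bf (E4)} \ $g_2 = (2a_2+1)(3b_2+1)(3w+1)$;

\smallskip
{\bf (E5)} \ $g_3 = g_2(w + cg_2)$.

\begin{lemma}\label{lem42}
The system {\rm (E1)-(E5)} has a solution in $\Lambda^{22}$ if and only if $P$ has a zero in $\Z^{11}$.
\end{lemma}

\begin{proof}
For $x \in \Lambda$, set $\iota(x) := 2\,{\rm Im}(x)/\sqrt 3$. The map $\iota : \Lambda \to \Z$ is $\Z$-linear with kernel $\Z$. The elements $2x+1$ and $3x+1$ are non-zero, so they have modulus at least $1$. Considering also the imaginary part, we see that $|3x+1| > |\iota(x)|$.

Take a solution in $\Lambda^{22}$. By Lemma \ref{lem41}, the $g_i$ are integers. By (E3) and (E4),
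$$|g_1| > |\iota(x_i)| \ \text{ for all } i \qquad \text{and} \qquad |g_2| > |\iota(w)|\, .$$
In particular, $g_1$ and $g_2$ are non-zero. By (E5), we have $\iota(w) = -g_2\,\iota(c)$, and hence $\iota(w) = 0$. This reads $\sum \iota(x_i)g_1^{i-1} = 0$. If some $\iota(x_i)$ were non-zero, the first non-zero one would be divisible by $g_1$, which is impossible. So all the $x_i$ are integers, and they form a zero of $P$.

Conversely, let $(x_i)$ be an integral zero of $P$. Every non-zero integer is of the form $(2a+1)(3b+1)$ with $a, b \in \Z$, since one of $\pm 2^k$ is congruent to $1$ modulo $3$. (This observation is due to Tung, see \cite{Su21}.) Moreover, for every non-zero integer $k$, the equation $f^2 - 2g^2 = 1$ has an integral solution in which $g$ is a non-zero multiple of $k$. Indeed, some positive power of $3 + 2\sqrt 2$ is congruent to $1$ modulo $k$. So we can choose successively $(f_1, g_1, a_1, b_1)$ and $(f_2, g_2, a_2, b_2)$ satisfying (E2), (E3) and (E4). Define
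$$f_3 + g_3\sqrt 2 := (f_2 + g_2\sqrt 2)^w\, .$$
The binomial formula gives $g_3 \equiv wf_2^{|w|-1}g_2$ modulo $g_2^3$. As $w$ is odd and $f_2^2 \equiv 1$ modulo $g_2^2$, we get $g_3 \equiv wg_2$ modulo $g_2^3$. So (E5) holds for some integer $c$.
\end{proof}

\noindent
{\it End of the proof of Theorem \ref{thm1}.}
Let $Z \subset \A^{34}$ be defined by (E1)-(E5) in the first $22$ coordinates and by the vanishing of the other ones. By Theorem \ref{thm31}, we can apply Theorem \ref{thm21} to $Z$. Together with Lemma \ref{lem42}, this gives the required variety $X$ in dimension $n_0$. For $n > n_0$, we take its product with $E^{n-n_0}$, which does not affect the conditions (2) and (3). The last assertion of the theorem follows from Theorem \ref{thm41}.
\hfill $\square$

\section{Complete curves on open varieties}\label{sect5}

In Step 3 of the proof of Proposition \ref{prop31}, the rationality of the curve forced a $1$-form to vanish on it. On an open variety, a torsor under a vector group has the same effect on curves of any genus.

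Fix an elliptic curve $F$ over $\Q$ without complex multiplication, with origin $O$. Let $\omega_F$ be a non-zero invariant $1$-form and $\xi$ a generator of $H^1(F, \sO_F)$, both defined over $\Q$. Blow up the origin of $F \times F^{11}$ and remove the proper transform of
$$D := \{O\} \times F^{11}\, .$$
Denote by $Y_0$ the resulting variety and by $q_0, \ldots, q_{11} : Y_0 \to F$ the projections. Given $P \in \Z[x_1, \ldots, x_{11}]$, consider the twelve classes
\begin{equation}\label{eq51}
P(x)\,q_0^*\xi \qquad \text{and} \qquad q_i^*\xi - x_i\,q_0^*\xi \quad (1 \le i \le 11)
\end{equation}
in $H^1(Y_0 \times \A^{11}, \sO)$. They define a ${\mathbb G}_a^{12}$-torsor $U \to Y_0 \times \A^{11}$. The variety $U$ is smooth and quasi-projective over $\Q$, of dimension $35$.

\begin{lemma}\label{lem51}
The variety $U_\C$ contains a complete curve if and only if $P$ has a zero in $\Z^{11}$.
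\end{lemma}

\begin{proof}
Let $x \in \Z^{11}$ be a zero of $P$. The curve $\{(p, x_1p, \ldots, x_{11}p) \,|\, p \in F\}$ meets $D$ only at the origin, and transversally. So its proper transform is a complete curve in $Y_0 \times \{x\}$. Multiplication by $x_i$ acts on $H^1(F, \sO_F)$ as the scalar $x_i$. Hence the classes (\ref{eq51}) vanish on this curve, and it lifts to $U$.

Conversely, let $f : \Delta \to U_\C$ be a non-constant morphism from a smooth connected projective curve. Its projection to $\A^{11}$ is a constant $x$. Its projection to $Y_0$ is not constant, because the torsor has affine fibers. The part of the exceptional divisor which lies in $Y_0$ is also affine. So the induced maps $f_0, \ldots, f_{11} : \Delta \to F$ are not all constant.

The classes (\ref{eq51}) vanish on $\Delta$. By Hodge theory, $H^1(\sO)$ of a smooth projective curve is functorially the complex conjugate of $H^0(\Omega^1)$. Therefore,
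$$\overline{P(x)}\,f_0^*\omega_F = 0 \qquad \text{and} \qquad f_i^*\omega_F = \overline{x_i}\,f_0^*\omega_F \quad (1 \le i \le 11)\, .$$
It follows that $f_0$ is not constant and $P(x) = 0$. Moreover, the image $\Gamma$ of $\Delta$ in $F \times F^{11}$ is tangent to the invariant direction $(1, \overline{x_1}, \ldots, \overline{x_{11}})$. So $\Gamma$ is smooth and \'etale over the first factor. By the definition of $Y_0$, its fiber $\Gamma \cap D$ over $O$ is reduced to the origin. Hence $\Gamma$ is the graph of a homomorphism $F \to F^{11}$ with differential $(\overline{x_i})$. As ${\rm End}\,(F_\C) = \Z$, we conclude that $x \in \Z^{11}$.
\end{proof}

\noindent
{\it Proof of Theorem \ref{thm2}.}
Replacing $P(x)$ in (\ref{eq51}) by a new coordinate $x_0$ gives a fixed quasi-projective variety over $\Q$, in which $U$ is the hypersurface $x_0 = P(x)$. So $U$ can be computed from $P$. The result follows from Lemma \ref{lem51} and Theorem \ref{thm41}.
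\hfill $\square$

\begin{remark}
For each degree, the curves and the morphisms considered in Theorems \ref{thm1} and \ref{thm2} are parametrized by schemes of finite type over $\Q$. So their existence is unchanged when $\C$ is replaced by another algebraically closed field of characteristic $0$. Both theorems therefore hold over any such field, in particular over $\Qb$.
\end{remark}

\end{document}
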